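\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\title{The Rational Homology of Wagoner's Complex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\In}{Inert}
\DeclareMathOperator{\SSE}{SSE}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Rips}{Rips}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diag}{diag}

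\begin{document}
\maketitle

\begin{abstract}
We prove that the group of inert automorphisms of a mixing subshift of finite type is rationally acyclic. Hence the automorphism group, and with it the corresponding component of Wagoner's complex of strong shift equivalences, has in every degree the rational homology of the image of the dimension representation. For the full shift on $n$ symbols the rational cohomology is an exterior algebra with one generator for each prime dividing $n$.
\end{abstract}

\section{Introduction}

Wagoner \cite{Wa87,Wa90,BW00} organized Williams' strong shift equivalences into a complex $\SSE(\{0,1\})$. Its components are the conjugacy classes of subshifts of finite type (SFTs), and the component of $X$ is a classifying space for $\Aut(X)$. The main invariant of this group is the dimension representation $\rho$, its action on the dimension module of $X$. The kernel $\In(X)$ consists of the \emph{inert} automorphisms. The image of $\rho$ is a group of rational matrices. The kernel is far larger: for infinite mixing $X$ it contains every finite group, free groups, and free abelian groups of infinite rank, see \cite{BLR}.

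So far the complex has been exploited in low dimensions. Its $2$-skeleton gives the sign-gyration relations \cite{KRW92} and the counterexample to Williams' conjecture \cite{KR99}. Its mixing components are the subject of the recent preprint \cite{Dec}, which decides conjugacy and counts the conjugacy classes in a shift equivalence class. In degree one, inert automorphisms need not be products of elements of finite order \cite{KRW00}, and the virtual finite order generation conjecture \cite{Bo08} predicts that this fails only by a finite index. The first homology of the stabilized automorphism group, where one may pass to powers of the shift, is studied in \cite{HKS}. Epperlein \cite{Ep} gave a streamlined construction of the complex and observed that no concrete application to the homology of $\Aut(X)$ was known. As far as we know, $H_k(\Aut(X);\Q)$ has not been determined for any $k\ge2$ and any infinite mixing SFT.

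We treat all degrees, without stabilization. For a finite shift invariant set $Z_0\subseteq X$, possibly empty, let $\In(X,Z_0)$ be the group of inert automorphisms fixing $Z_0$ pointwise.

\begin{thm}\label{thm:main}
Let $X$ be a mixing SFT and let $Z_0\subseteq X$ be finite and shift invariant. Then $H_k(\In(X,Z_0);\Q)=0$ for all $k\geq1$.
\end{thm}

\begin{cor}\label{cor:main}
For every irreducible SFT $X$ the dimension representation induces an isomorphism
\[H_*(\Aut(X);\Q)\cong H_*(\rho(\Aut(X));\Q).\]
In particular the following hold.
\begin{enumerate}[(a)]
\item For the full shift on $n$ symbols, $H^*(\Aut(X);\Q)$ is an exterior algebra with one generator of degree one for each prime dividing $n$.
\item $H_k(\Aut(X);\Q)=0$ for all large $k$.
\item Every homomorphism from $\Aut(X)$ to a torsion-free abelian group factors through $\rho$.
\end{enumerate}
\end{cor}

Thus Wagoner's complex for the full $2$-shift is a rational homology circle. Theorem~\ref{thm:main} fails with integer coefficients, because inert automorphisms can permute periodic orbits by odd permutations. We do not compute the torsion.

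Several ingredients have older sources. Elementary operations on nonnegative polynomial matrices come from positive K-theory \cite{KRW00,BW04}. Section~\ref{sec:bordered} is a functorial form of the extension of inert automorphisms from subsystems \cite{KR91,BK}. Lemmas~\ref{lem:affine} and~\ref{lem:triangular} adapt Suslin's proof that Volodin's space is acyclic \cite{Su81}; versions for powers of an ideal appear in \cite{GH,Iw}. Computing the homology of a matrix group from simplices near the identity is an idea we take from \cite{Su84}. Our proof does not use \cite{Dec}.

Section~\ref{sec:outline} recalls Wagoner's complex and describes the argument without proofs. In Sections~\ref{sec:bordered} and~\ref{sec:entropy} we compare an SFT with its subsystems, and Section~\ref{sec:congruence} supplies the algebra. Sections~\ref{sec:flags} and~\ref{sec:matrices} contain the two halves of the induction step, and Section~\ref{sec:proof} concludes. A connectivity theorem for matrix groups is proved in Appendix~\ref{sec:rips}.

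\section{Wagoner's Complex and the Plan of the Proof}\label{sec:outline}

From now on homology has rational coefficients and $R=\Z[t]$. Inequalities between matrices of power series are meant coefficientwise, and $\one$ is a column of ones. For standard symbolic dynamics we refer to \cite{LM}.

A \emph{graph} is a finite directed graph whose edges have lengths in $\{0,1,2,\dots\}$ and which has no cycle of length zero. We record it by a matrix $E$ over $\Z_{\ge0}[t]$. Its bi-infinite paths, with integer times at the vertices such that each edge lasts for its length, form an SFT, the \emph{core} of the graph. The core has zeta function $1/\det(I-E)$. Its dimension module $\DD$ is generated over $\Z[t^{\pm1}]$ by the vertices, subject to $v=\sum_wE_{vw}w$, and is ordered by the cone they span.

Let $A$ be a set of edges containing no cycle. \emph{Skipping} $A$ produces the graph whose edges are the paths made of zero or more edges of $A$ followed by one other edge. It has the same vertices and the same infinite paths, and its matrix $E'$ satisfies $I-E=(I-A)(I-E')$.

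We use Wagoner's theorem \cite{Wa87,Wa90}, \cite[Corollary 8.2]{Ep} in the following form. Let $Y$ be an SFT and $H\le\Aut(Y)$. Every class in $H_k(H)$ is carried by a \emph{family}. This is a finite connected simplicial complex $K$ with totally ordered vertices, a vertex shift $Y_i\cong Y$ for each vertex, and an elementary conjugacy $(R_{ij},S_{ij})$ for each edge $i<j$, such that triangles commute and the monodromy lies in $H$. A simplex $\tau=\{i_0<\dots<i_p\}$ gives a \emph{layered graph}. Its vertices in layer $i$ are the symbols of $Y_i$, and its edges are given by $R_{i_0i_1},\dots,R_{i_{p-1}i_p}$ and $tS_{i_0i_p}$. By the triangle equations its core is canonically each $Y_i$, $i\in\tau$. We may replace all $Y_i$ simultaneously by their presentations with blocks $[-L,L]$.

The proof is by induction on $k$. An inclusion of SFTs induces a map on the homology of the inert groups (Lemma~\ref{lem:induced}), and every class for $X$ comes from subsystems $Y$ of smaller entropy (Theorem~\ref{thm:lower}). We represent a class for $Y$ by nonnegative polynomial matrices related by triangular row operations. Then we deform it to zero through SFTs which are still small enough to embed in $X$ (Section~\ref{sec:matrices}). The dimension module changes along the way, and this leaves an obstruction in degree $k+1$. The entropy gap between $Y$ and $X$ lets us identify the obstruction with a homology class of a congruence subgroup of $\SL(\Z[t])$. There it vanishes by algebraic K-theory (Theorems~\ref{thm:congruence} and~\ref{thm:obstruction}).

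\section{Bordered Graphs}\label{sec:bordered}

Fix a finite system $Z_0$. Our SFTs come with an embedding of $Z_0$, which maps between them must respect. A \emph{formal isomorphism} $Y\dashrightarrow Y'$ is an isomorphism of ordered dimension modules. By Krieger's theorem \cite[Section 7.5]{LM} it comes from a shift equivalence, up to a power of $t$. Let $\II(Y)$ be the groupoid whose objects are the formal isomorphisms $Y\dashrightarrow Y'$ and whose morphisms are the conjugacies compatible with them. The automorphism group of an object is $\In(Y',Z_0)$.

A functor between groupoids is a \emph{rational equivalence} if it is full and essentially surjective and has locally finite kernels. It then induces a bijection on components and an isomorphism on homology.

\begin{defn}
A \emph{bordered graph} is a graph with labelled \emph{sources}, which have no incoming edges, and labelled \emph{sinks}, which have no outgoing edges. Consider the timed paths that are left-infinite or start at a source, and are right-infinite or end at a sink. Pad them with the labels of their ends and take the closure. This is an SFT. An \emph{isomorphism} of bordered graphs is a conjugacy of these SFTs which leaves the padding in place.
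\end{defn}

For a bordered graph $G$ define $M(G)$ like $\DD$, but without the relations at the sinks. The sinks span a free submodule with quotient $\DD$. So an element of $M(G)$ is determined by its class in $\DD$ and its \emph{arrival series}, that is, its coordinates in $M(G)\otimes\Q(t)$ with respect to the sinks. For a vertex these series count the paths to the sinks. A compact open set of paths with a common past has a class in $M(G)$. An isomorphism of bordered graphs preserves its arrival series, and hence induces an isomorphism of the modules $M$. We say that a formal isomorphism of cores \emph{lifts} if it comes from an isomorphism $M(G)\to M(G')$ matching sources and sinks. Such a lift is unique.

\begin{lem}\label{lem:extension}
Let $G$ be a bordered graph with core $Y$.
\begin{enumerate}[(a)]
\item The automorphisms of $G$ which are trivial on $Y$ form a locally finite group.
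\item A conjugacy from $Y$ to the core of $G'$ extends to an isomorphism $G\to G'$ if and only if its formal isomorphism lifts.
\item For every formal isomorphism $Y\dashrightarrow Y'$ there is a $G'$ with core $Y'$ for which it lifts.
\end{enumerate}
\end{lem}
\begin{proof}
Fix a conjugacy from $Y$ to the edge shift of a non-degenerate integer matrix $A$. Outside a bounded neighborhood of its ends, a path of $G$ reads a word of $Y$. Recode this part by the block map, and store a sufficiently long piece at each end as a single edge. For large $n$ this extends the conjugacy to an isomorphism from $G$ to a \emph{normal form}. The normal form consists of the graph $tA$, edges $t^nB$ from the sources, edges $t^nC$ to the sinks, and direct edges of length less than $2n$ from sources to sinks. If $F$ counts the paths from sources to sinks, the direct edges are given by $F$ modulo $t^{2n}$. Increasing $n$ by one replaces $B,C$ by $BA,AC$.

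Finitely many automorphisms as in (a) only read and change a bounded neighborhood of the ends. So for large $n$ they just permute parallel edges of the normal form.

For (b), put both graphs in normal form over the same $A$. Given a lift, the matrices $F$ agree. The sources have the same classes, so the matrices $BA^j$ agree for large $j$. The series $t^n(I-tA)^{-1}C$ agree modulo Laurent polynomials, so the $A^jC$ agree for large $j$. Hence the normal forms eventually coincide. The converse was noted above.

For (c), take a shift equivalence $(R',S')$ of lag $\ell$ from $A$ to $A'$. Use the edges $t^nBR'$ and $t^{n+\ell}S'C$, and $F$ modulo $t^{2n+\ell}$ for the direct edges. A power of $t$ is absorbed by moving length between the first two kinds of edges.
\end{proof}

To \emph{glue} $G$ is to add finitely many vertices and edges, where the new edges start at sinks or new vertices and end at sources or new vertices. An isomorphism of bordered graphs acts on the glued paths segment by segment. A lifted formal isomorphism also induces one of the glued cores; it preserves the order by the normal form in (c).

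\begin{lem}\label{lem:inert}
Let $G$ have core $Y$, and let $X$ be the core after gluing. An automorphism $g$ of $G$ is inert on $Y$ if and only if it is inert on $X$.
\end{lem}
\begin{proof}
The map $g-1$ takes $M(G)$ into its torsion submodule, which injects into $\DD(Y)$. The module $\DD(X)$ is obtained from $M(G)$ by adding a free generator for each new vertex and imposing as many relations as the resulting rank. As $\DD(X)$ is a torsion module, these relations span a free submodule. So the torsion of $M(G)$ also injects into $\DD(X)$. Both conditions therefore say that $g=1$ on $M(G)$.
\end{proof}

Let $\II(G)$ be the groupoid of bordered graphs $G'$ with a lifted formal isomorphism from $G$. By Lemma~\ref{lem:extension}, $\II(G)\to\II(Y)$ is a rational equivalence. If $Y\subseteq X$ are SFTs, present $Y$ by a subgraph of a graph for $X$ and cut all other edges. This writes $X$ as a gluing of a bordered graph $G$ with core $Y$. The functors $\II(Y)\leftarrow\II(G)\to\II(X)$ give \emph{extension maps} on components and on homology. In particular we get $H_*(\In(Y,Z_0))\to H_*(\In(X,Z_0))$.

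\begin{lem}\label{lem:induced}
The extension maps do not depend on how $X$ is written as a gluing with core $Y$, and they are compatible with composition of inclusions.
\end{lem}
\begin{proof}
Moving all cuts inwards by a fixed distance does not change the maps, since the old bordered graph is a gluing of the new one. In any description, the cuts in a point of $X$ are at bounded distance from the occurrences of words forbidden in $Y$, and conversely. Given two descriptions, form a third. Its segments are the stretches at distance more than $n$ from the cuts of the first, and its sources and sinks record the adjacent $2n$ symbols outside the segment. For large $n$ this bordered graph is a gluing of either given one with its cuts moved inwards by $2n$. This proves independence. For a composition, present all three SFTs in one graph and glue in two stages.
\end{proof}

We will use two facts about embeddings. Write $q_n$ for the number of points of least period $n$.
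\begin{itemize}
\item Krieger's marker lemma \cite[Lemma 10.1.8]{LM}: every subshift has a clopen set with return times at least $n$ which meets every orbit except the periodic orbits of length less than $n$.
\item The relative embedding theorem \cite[Theorem 1.4]{Me}: let $W\subseteq W'$ be subshifts and $X$ a mixing SFT with $h(W')<h(X)$ and $q_n(W')\le q_n(X)$ for all $n$. Then every embedding $W\to X$ extends to an embedding of $W'$.
\end{itemize}
Given $n_0$, call an SFT \emph{$\alpha$-thin} if $Z_0$ is the set of all its points of least period less than $n_0$, and $q_n\le\alpha^n$ for $n\ge n_0$. Call it \emph{$\beta$-thick} if it is mixing and $q_n\ge\beta^n$ for $n\ge n_0$.

\begin{lem}\label{lem:unique}
Let $1<\alpha<\beta$ and let $n_0$ be large in terms of $\alpha,\beta$. Every $\alpha$-thin $Y$ embeds in every $\beta$-thick $X$. Any two embeddings differ by an element of $\In(X,Z_0)$, and so have the same extension maps.
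\end{lem}
\begin{proof}
Existence follows from the embedding theorem. Choose a marker set in $Y$ with return times at least $n_0$. Let $\tilde Y$ be the SFT obtained by labelling each visit to it with $0$ or $1$. The constant labellings give two copies of $Y$ which meet exactly in $Z_0$. Exchanging the labels is inert, fixes $Z_0$ and swaps the copies. Moreover $q_n(\tilde Y)\le n2^{n/n_0}\alpha^n$.

If the images of two embeddings meet only in $Z_0$, they extend to an embedding of $\tilde Y$. The swap then extends to $X$ by Lemmas~\ref{lem:extension} and~\ref{lem:inert}. For arbitrary embeddings $i,j$, attach another copy of $Y$ along $Z_0$ to the subshift $i(Y)\cup j(Y)$ and extend the inclusion. This gives a third embedding whose image meets the other two only in $Z_0$.
\end{proof}

\section{Lowering the Entropy}\label{sec:entropy}

\begin{thm}\label{thm:lower}
Let $X$ be an infinite mixing SFT. Then $H_k(\In(X,Z_0))$ is spanned by the images of $H_k(\In(Y,Z_0))$ for SFTs $Z_0\subseteq Y\subsetneq X$.
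\end{thm}
\begin{proof}
Attach a source $m$ and a sink $c$ to a graph for $X$. The automorphisms of this bordered graph which restrict to $\In(X,Z_0)$ form an extension of that group with locally finite kernel. Represent a given class by a family $K$ for this extension.

Pass to blocks $[-L,L]$. For each vertex $i$ choose a symbol $w_i$ of layer $i$ independently at random, using the measure of maximal entropy of $X$. Let $\ell=\lfloor L/10\rfloor$. For large $L$, with high probability, no word of length $\ell$ occurs at two different places in the words $w_i$ of a simplex, after recoding them to a common layer. Cut the layered graph of $\tau$ at the $w_i$, $i\in\tau$. This gives a bordered graph $G_\tau$ with sources $m,w_i^+$ and sinks $c,w_i^-$.

Its core is infinite and mixing, contains $Z_0$, and is connected to every source and sink. Indeed, the $w_i$ contain no long stretch of bounded period. So if steering a path onto a fixed periodic orbit creates an occurrence of some $w_i$, this occurrence ends within $\ell+O(1)$ steps. By the absence of repetitions this cannot happen at two times $3\ell$ apart, or directly after a source. The same holds backwards, and we can use two periodic orbits of coprime lengths.

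We now split off a delayed copy of $m$ from each $w_i^+$, and a delayed copy of $c$ from each $w_i^-$. That is, we write $G_\tau$ as a gluing of a bordered graph $G'_\tau$ with the same core, with sources $m',u_i^+$ and sinks $c',u_i^-$. The new edges are
\[m\to m',\quad w_i^+\to u_i^+,\quad c'\to c,\quad u_i^-\to w_i^-\]
of length zero, and $w_i^+\to m'$ and $c'\to w_i^-$ of length $n$. To get $G'_\tau$ from a normal form, subtract $t^n$ times the row of $m$ from the rows of the $w_i^+$, and likewise for the columns. For large $n$ all entries stay nonnegative, because all path counts involved are eventually comparable to the powers of the Perron eigenvalue. We use one $n$ for all $\tau$.

The rational equivalences $\II(G'_\tau)\to\II(G_\tau)$ are compatible with passing to a face, which means closing some cuts. So our class comes from the homotopy colimit of the groupoids $\II(G'_\tau)$. Closing the cut at $w_i$ creates an edge $e_i$ of length $2n$ from $c'$ to $m'$, and these edges are parallel. For a face $\tau'\subseteq\tau$ the group $\Sym(\tau')$ permutes the $e_i$, $i\in\tau'$. It acts by inert automorphisms which fix $Z_0$ and commute with those of $G'_\tau$. Consider
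\[\II(G'_\tau)\longrightarrow\II(G'_\tau)\times\Sym(\tau')\longleftarrow\II(G'_\tau)\times(\Sym(\tau')\ltimes\tau'),\]
where the last factor is the action groupoid. Both functors are homology isomorphisms over $\II(X)$. They are natural for shrinking $\tau$ and enlarging $\tau'$. The projection $(\tau',\tau)\mapsto\tau$ is homotopy cofinal, since the pairs inside a fixed simplex form a subdivision of it. Hence our class also comes from the homotopy colimit of the groupoids on the right.

Their map to $\II(X)$ factors through the groupoid of objects of $\II(X)$ cut at a single edge $e$. By Lemma~\ref{lem:inert}, an automorphism in that groupoid is inert on the proper subsystem avoiding $e$. This proves the theorem.
\end{proof}

\section{Congruence Subgroups}\label{sec:congruence}

Let $\Gamma_N$ be the kernel of $\SL(R)\to\SL(R/t^N)$ for the stable special linear group. Let $\Delta_N\le\Gamma_N$ be the normal closure in $\SL(R)$ of the elementary matrices of level $t^N$. By \cite{Ti}, the group generated by these elementary matrices contains $\Delta_{2N}$.

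For a strict partial order $\Pi$ on a finite set, let $T_\Pi(N)$ be the group of matrices $I+F$ with $F$ supported on $\Pi$ and with entries in $t^NR$. Let $\Pi[p]$ be the order obtained by replacing each element $v$ by a chain $v=v_1<\dots<v_p$.

A class in $H_q(G)$ is \emph{primitive} if its image under the diagonal has no terms in $H_i\otimes H_{q-i}$ for $0<i<q$. For a primitive class $x$ and commuting homomorphisms $f_1,f_2$ we have $(f_1f_2)_*x=f_{1*}x+f_{2*}x$. A homomorphism which is zero on $H_1,\dots,H_{q-1}$ sends every class of degree $q$ to a primitive one.

\begin{lem}\label{lem:affine}
Let $f(g)=\left(\begin{smallmatrix}g'&v\\0&1\end{smallmatrix}\right)$ be a homomorphism to $\Gamma_{2N}$, where $v$ is a column. Let $f_0$ be obtained by setting $v=0$. Then $f$ and $f_0$ agree on primitive classes as maps to $\Gamma_N$.
\end{lem}
\begin{proof}
Add a second copy of the coordinates of $g'$. Let $f_2$ act on this copy and on the same last coordinate, with entries $g'$ and $-t^{-N}v$. It commutes with $f$ and $f_0$. Let $u$ be the matrix that adds $t^N$ times the second copy to the first. Conjugation by $u$ takes $ff_2$ to $f_0f_2$. Now cancel $f_{2*}x$.
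\end{proof}

\begin{lem}\label{lem:triangular}
The inclusion $T_\Pi(2^qN)\to T_{\Pi[2^q]}(N)$ is zero on $H_1,\dots,H_q$.
\end{lem}
\begin{proof}
Apply the preceding proof to $T_\Pi(2N)$, with a maximal element as last coordinate. All matrices used lie in $T_{\Pi[2]}(N)$. Removing one maximal element after another shows that primitive classes die in that group. The claim follows by induction on $q$.
\end{proof}

\begin{thm}\label{thm:congruence}
For all $q,N\ge1$ there is $N'\ge N$ such that $H_q(\Delta_{N'})\to H_q(\Delta_N)$ is zero.
\end{thm}
\begin{proof}
We have $K_*(R)=K_*(\Z)$ by \cite{Qu}. By Goodwillie's theorem \cite{Go} there is a natural isomorphism
\[K_{j+1}(R/t^N,(t))\otimes\Q\cong HC_j(\Q[t]/t^N,(t)).\]
The right side is zero for odd $j$, and for $j=2i$ it lies in $t$-degrees strictly between $iN$ and $(i+1)N$, see \cite[Section 5.4]{Lo}. So for $j\ge1$ the map from level $2N$ to level $N$ is zero. For these rings $H_*(\SL)$ is the free graded commutative algebra on the rational K-groups of degree at least two. Hence $H_*(\SL(R))\to\{H_*(\SL(R/t^N))\}_N$ is a pro-isomorphism.

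We show by induction on $q$ that $\{H_q(\Gamma_N)\}_N$ is pro-zero. By the induction hypothesis and the Hochschild--Serre spectral sequence, its coinvariants under $\SL(R)$ are pro-zero. So it suffices that, for $N'$ large, $\SL(R)$ fixes the image of $H_q(\Gamma_{N'})$ in $H_q(\Gamma_N)$. Choose $N'$ such that all these classes become primitive in $\Gamma_{2N}$. Each of them then comes from a primitive class for $m\times m$ matrices, for all large $m$. By Lemma~\ref{lem:affine} and its transpose, its image is fixed by the elementary matrices in positions $(i,m+1)$ and $(m+1,i)$. These generate $\SL(R)$.

Finally $\Gamma_N/\Delta_N=K_1(R,(t^N))\cong K_2(R/t^N,(t))$ is a torsion abelian group. It acts trivially on $H_*(\Delta_N)$, since $\diag(g,I,g^{-1})\in\Delta_N$ for $g\in\Gamma_N$. Thus $H_*(\Delta_N)=H_*(\Gamma_N)$.
\end{proof}

We need to see this homology on small simplices. Fix $0<r<1$ and put
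\[|f|=\sum_n|f_n|r^n,\qquad\|F\|=\max_i\sum_j|F_{ij}|,\qquad\nu(F)=\sum_j\max_i|F_{ij}|.\]
Then $\|F\|\le\nu(F)$, $|\operatorname{tr}F|\le\nu(F)$ and $\nu(AFB)\le\|A\|\,\nu(F)\,\|B\|$. An integer series of small norm is divisible by a high power of $t$. Let $d(P,P')$ be the larger of $\nu(P^{-1}P'-I)$ and $\nu(P'^{-1}P-I)$. Then $\log(1+d)$ is a left-invariant metric. Let $\Rips_\eps(G)$ be the complex of all tuples in $G$ with mutual distances $d\le\eps$. Call an inclusion \emph{$q$-trivial} if every map of a sphere of dimension $0,\dots,q$ to the smaller space extends over the disk in the larger one.

\begin{thm}\label{thm:rips}
For all $q$ and $r$ there is $C$ with the following property. Let $G$ be a group $T_\Pi(N)$, or the group of $m\times m$ matrices in $\Gamma_N$. If $r^N\le\eps\le1/C$, then $\Rips_\eps(G)\subseteq\Rips_{C\eps}(G)$ is $q$-trivial. Moreover $G$ is then dense in the corresponding group over the ring of integer power series of finite norm.
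\end{thm}

It is essential that $C$ does not depend on the size of the matrices. The proof is in Appendix~\ref{sec:rips}. We use the theorem together with the following observation.

\begin{lem}\label{lem:quotient}
Let a group $\Delta$ act freely on complexes $B_0\subseteq B_1\subseteq\dots\subseteq B_n$ with $(q+1)$-trivial inclusions. If $n$ is large in terms of $q$, then the kernel of $H_q(B_0/\Delta)\to H_q(\Delta)$ dies in $H_q(B_n/\Delta)$.
\end{lem}
\begin{proof}
A composition of $q+2$ of the inclusions is null-homotopic on the $(q+1)$-skeleton. So we can construct, degree by degree, an equivariant chain map from a free resolution of $\Q$, through degree $q+1$, to the chains of some $B_j$. In the same way we construct, through degree $q$, a homotopy from the inclusion of $B_0$ to the composite through the resolution.
\end{proof}

\section{A Complex of Flags}\label{sec:flags}

In this section and the next, fix $k\ge1$ and assume Theorem~\ref{thm:main} in degrees $1,\dots,k-1$. Fix a mixing SFT $X$, a nonempty SFT $Y\subsetneq X$, and numbers
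\[e^{h(Y)}<r^{-1}<\alpha_1<\alpha_2<\kappa<\alpha_3<\alpha_4<e^{h(X)},\qquad\alpha_3<\kappa^2.\]
Let $n_0$ be large in terms of these data, and let $Z_0$ be the set of points of $Y$ of least period less than $n_0$. Then $Y$ is $\alpha_1$-thin and $X$ is $\alpha_4$-thick. Lemma~\ref{lem:unique} gives, for every $\alpha_3$-thin $Y'$, a canonical map
\[\phi:H_k(\II(Y'))\to H_k(\In(X,Z_0)).\]
On each component it is defined by embedding the corresponding SFT in $X$. These maps are compatible with extension maps. Our aim is a criterion for $\phi$ to vanish on a class. Put
\[a=\sum_{n_0\le n<2n_0}\lceil r^{-n}\rceil t^n,\qquad w=\sum_{n_0\le n<2n_0}\lceil\kappa^n\rceil t^n.\]

Let $S$ be a finite set. A \emph{colored graph} is a graph whose vertices include the \emph{ports} $S\sqcup\{0\}$ and whose edges have colors $0,\dots,p$, where edges of positive color end at ports. It defines a bordered graph: attach a source to each port by an edge of length zero, and redirect each edge of color $l\ge1$ into a port $v$ to a sink $(l,v)$. Its core and its isomorphisms are those of this bordered graph. It has \emph{type} $(Q_0,\dots,Q_p)$ if its module $M$ is generated by the column $\mathbf s$ of sources and the columns $\mathbf e_l$ of sinks, with defining relations
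\[Q_0\,\mathbf s=\sum_{l=1}^p(Q_{l-1}-Q_l)\,\mathbf e_l.\]
This condition is unchanged if all $Q_l$ are multiplied on the left by one matrix invertible over $R$. For example, if all vertices are ports and $E_l$ records the edges of color at most $l$, then the graph has type $(I-E_0,\dots,I-E_p)$. Merging the colors $l$ and $l+1$ deletes $Q_l$ from the type, and removing the edges of color $p$ deletes $Q_p$.

\begin{defn}
A tuple $(Q_0,\dots,Q_p)$ of matrices over $R$ is a \emph{flag} if it is the type of a colored graph with mixing core in which every source leads to the core and every non-isolated sink is reached from the core. Let $\TT(Q_0,\dots,Q_p)$ be the groupoid of these graphs, with an embedding of $Z_0$ in the core.
\end{defn}

Faces of flags are flags, and the groupoids $\TT$ form a semi-simplicial groupoid. For mixing cores the order on $\DD$ is given by the Perron functional, so matching the sources of two graphs of the same type gives a formal isomorphism. By Lemma~\ref{lem:extension}, if $Y'$ is the core of one object, then
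\begin{equation}\label{eq:fibre}
\TT(Q_0,\dots,Q_p)\to\II(Y')\quad\text{is a rational equivalence.}
\end{equation}
Under \eqref{eq:fibre} the face map deleting $Q_0$ is an extension map, and the other face maps are homology isomorphisms.

\begin{lem}\label{lem:criterion}
Let $(Q_0)$ be a flag. Suppose the matrices $F_l=Q_0^{-1}(Q_{l-1}-Q_l)$ are nonnegative power series and $\sum_lF_l(0)$ is nilpotent. Suppose each nonzero column of each $F_l$ has a pole at the smallest positive zero of $\det Q_0$. Then $(Q_0,\dots,Q_p)$ is a flag. Conversely, every flag has these properties.
\end{lem}
\begin{proof}
Put a graph of type $Q_0$ in normal form. The module given by the relations above is an extension of its dimension module by the free module on the sinks. Lifts of the vertices have arrival series $t^n(I-tA)^{-1}C$ modulo Laurent polynomials, for an integer matrix $C$. The sources generate the dimension module, so a zero column of $F_l$ gives a column of $C$ killed by a power of $A$. Every other column has positive Perron component. Hence $C\ge0$ after increasing $n$, and the $F_l$ supply the direct edges. The converse follows by counting paths.
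\end{proof}

Let $I-J$ be the matrix of a graph on $S$ whose core is a finite subsystem of $Y$ containing $Z_0$, and suppose $\|J^{\pm1}\|\le c_0$. Let $\eps>0$ be small and $r^N\le\eps$. Constants in $O(\cdot)$ may depend on $k,r,n_0,c_0$ and earlier constants, but never on $\eps$, $N$, $S$ or otherwise on $J$.

\begin{defn}
A flag $(Q)$ is \emph{$C$-admissible} if, with port $0$ written last,
\[Q=\begin{pmatrix}P&-Px\\-h'&1-a-h_0\end{pmatrix},\]
where
\begin{itemize}
\item $d(P,\gamma J)\le C\eps$ for some $\gamma\in\Gamma_N$,
\item $x\ge\one$ and $\|x\|\le C$,
\item the row $h=(h',h_0)$ satisfies $h\ge0$ and $\|h\|\le C\eps$.
\end{itemize}
Let $\BB_C$ be the complex of flags of $C$-admissible matrices whose blocks $P$ have mutual distances at most $C\eps$.
\end{defn}

We may enlarge $S$ by giving each new port a single edge of length zero to port $0$. This adds an identity block to $P$ and $J$, and entries $1$ to $x$. We let $\BB_C$ denote the union over all enlargements. Then $\Gamma_N$ acts freely on it by left multiplication with $\diag(\gamma,1)$. For $\Delta\le\Gamma_N$ write $\TT(\BB_C/\Delta)$ for the semi-simplicial groupoid over the quotient.

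For admissible $Q$ put $g=(1-a-h_0-h'x)^{-1}$. Then
\begin{equation}\label{eq:inverse}
\det Q=\frac{\det P}{g},\qquad
Q^{-1}\diag(P,1)=\diag(I,0)+\begin{pmatrix}x\\1\end{pmatrix}g\begin{pmatrix}h'&1\end{pmatrix}.
\end{equation}
Also $\det P=(1+O(\eps))\det J$. Let $Q^+$ be obtained by subtracting $w$ from the entry $(0,0)$. Then $(Q,Q^+)$ is a flag and $\det Q^+=(1-wg)\det Q$.

For small $\eps$, cores of type $Q$ are $\alpha_1$-thin, and cores of type $Q^+$ are $\alpha_3$-thin and $\alpha_2$-thick. Indeed, both determinants agree with $\det J$ modulo $t^{n_0}$. At a fixed point of $(\alpha_1^{-1},r)$, respectively $(\alpha_3^{-1},\kappa^{-1})$, the logarithm of the zeta function converges and is at most $\log\zeta_Y(r)+1$. This gives the upper bounds. The factor $1-wg$ contributes at least $\kappa^n$ points of period $n$ for $n\ge n_0$, and $\alpha_3<\kappa^2$ gives the lower bound. In particular $\phi$ is defined on $H_k(\TT(Q))$ and $H_k(\TT(Q^+))$.

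\begin{thm}\label{thm:obstruction}
Given $C$, let $\eps$ be small enough. There is $N'\ge N$, depending only on $N$ and $k$, such that $\phi$ vanishes on the kernel of
\[\bigoplus_QH_k(\TT(Q))\to H_k\bigl(\TT(\BB_C/\Delta_{N'})\bigr),\]
where $Q$ runs over the vertices of $\BB_C/\Delta_{N'}$.
\end{thm}

The proof needs two lemmas. For $\gamma\in\Gamma_N$ let
\[Q_\gamma=\diag(\gamma,1)\begin{pmatrix}J&-\one\\-b&1-a\end{pmatrix},\]
where $S$ is large enough to support $\gamma$ and $b=t^n(1,\dots,1)$ has norm at most $\eps$. This is the type of a primitive graph, so it is $O(1)$-admissible.

\begin{lem}\label{lem:connected}
For every $C$ there is $C'$ such that $\BB_C\subseteq\BB_{C'}$ is $(k+2)$-trivial for small $\eps$.
\end{lem}
\begin{proof}
Let $Q_1,\dots,Q_m$ be boundedly many $O(1)$-admissible matrices whose blocks $P_i$ are $O(\eps)$-close. We construct an $O(1)$-admissible $Q_*$ which can be appended to every flag formed from them.

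Put $P_*=P_1$. Let $x_*$ be a polynomial truncation of $\sum_jx_j$ with error at most $\eps$. Put $h_*=\sum_jh_j+3(t^{m_v})_v$, with exponents still to be chosen. By \eqref{eq:inverse},
\[Q_i^{-1}(Q_j-Q_*)=\begin{pmatrix}\Theta\\0\end{pmatrix}+\begin{pmatrix}x_i\\1\end{pmatrix}g_i\,(h_i'\Theta+h_*-h_j),\]
where $\Theta=P_i^{-1}(P_j-P_1\mid P_1x_*-P_jx_j)$. The negative part $\Theta^-$ satisfies $\nu(\Theta^-)=O(\eps)$. So we can choose the $m_v$ with $\sum_vr^{m_v}=O(\eps)$ such that, for all $i,j$, the entries of $\Theta^-$ and $h_i'\Theta^-$ in column $v$ have norm at most $r^{m_v+n_0}$.

From $ag_i\le g_i$ we get $t^ng_i\le r^ng_i$ for all $n\ge n_0$. A nonnegative integer series $f$ with $|f|\le r^{m_v+n_0}$ is divisible by $t^{m_v+n_0}$, and therefore $f\le fg_i\le t^{m_v}g_i$. It follows that every entry in column $v$ of $Q_i^{-1}(Q_j-Q_*)$ is at least $t^{m_v}g_i$. Constant terms occur only in the rows $S$ of column $0$. So Lemma~\ref{lem:criterion} applies.

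Now take a simplicial sphere in $\BB_C$, and for the moment allow all tuples with $O(\eps)$-close blocks as simplices. Move each vertex to a nearby $Q_\gamma$. By Theorem~\ref{thm:rips} the sphere then bounds a disk. For each simplex $\tau$ of the disk, in order of dimension, choose a matrix $Q_\tau$ as above for its vertices and for the matrices of its proper faces. This maps the barycentric subdivision of the disk to some $\BB_{C'}$. Its boundary is joined to the original sphere by the usual cylinder. The simplices of this cylinder are original flags followed by chains of matrices $Q_\tau$, so they are flags too.
\end{proof}

The groupoids $\TT(Q)$ need not be connected. We repair this by passing to $Q^+$. Adding $w$ as an extra color changes the groupoids only by rational equivalences, and merging this color into color $0$ gives a map to the groupoids $\TT(Q_0^+,\dots,Q_p^+)$. On homology it commutes with $\phi$. Write $G\mapsto G^+$ for its effect on components.

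\begin{lem}\label{lem:components}
Let $\eps$ be small in terms of $C$, and fix a component of $\TT(\BB_C/\Delta_{2N})$. One can choose a component of $\TT(Q^+)$ for every vertex $Q$ of $\BB_C/\Delta_{2N}$, compatibly with extension along edges, such that $G^+$ is chosen whenever $G$ lies in the fixed component.
\end{lem}
\begin{proof}
Let $\theta:Y'\dashrightarrow Y''$ be a formal isomorphism of $\alpha_1$-thin SFTs, and let $X'$ be $\alpha_2$-thick. Given an object $X'\dashrightarrow X''$ of $\II(X')$, embed $Y'$ in $X''$, extend $\theta$, and compose. By Lemma~\ref{lem:unique} this defines a self-map $[\theta]$ of the disjoint union of all the sets $\pi_0\II(X')$. It has the following properties.
\begin{itemize}
\item $[\theta'\theta]=[\theta'][\theta]$, and $[\theta]=1$ if $\theta$ comes from a conjugacy.
\item $[\theta]$ does not change if $\theta$ is extended to a larger $\alpha_1$-thin SFT.
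\item $[\theta]$ commutes with extension maps between thick SFTs.
\end{itemize}
The last two follow from Lemma~\ref{lem:induced}. Let $\mathfrak G$ be the permutation group generated by all $[\theta]$.

Choose an object $G_Q$ over every vertex of $\BB_{C'}/\Gamma_N$, for $C'$ large in terms of $C$. Label an edge $(Q,Q')$ by $[\theta]$, where $\theta$ is the formal isomorphism from the extension of $G_Q$ to $G_{Q'}$ which matches the sources. This is a cocycle with values in $\mathfrak G$. Its holonomy is trivial on loops which lift to loops in $\TT$. By Lemma~\ref{lem:connected}, its holonomy on $\BB_C/\Gamma_N$ factors through a homomorphism $\Gamma_N\to\mathfrak G$.

This homomorphism kills the elementary matrices of level $t^N$. To see it, write $Q_I=I-E$ and let $A$ be a single edge of length $n\ge N$ between two different ports in $S$. Skipping $A$ in the graph $E+A$ gives $E+AE$. So the flags $(Q_I,Q_I-A)$ and $(Q_I,Q_I-AE)$ form a loop which lifts to $\TT$ and has deck transformation $I-A$. Hence $\Delta_{2N}$ lies in the kernel.

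The cocycle is therefore a coboundary on $\BB_C/\Delta_{2N}$. That is, there are elements $u(G)\in\mathfrak G$, constant on components of $\TT(\BB_C/\Delta_{2N})$, with $u(G')=[G\dashrightarrow G']\,u(G)$ for objects over the same vertex. Normalize $u$ to be $1$ on the fixed component, and choose $u(G)^{-1}G^+$ over $Q$. This does not depend on $G\in\TT(Q)$, because $[G\dashrightarrow G']$ takes $G^+$ to $G'^+$. It is compatible with edges by the third property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:obstruction}]
By Theorem~\ref{thm:congruence} choose $N'\ge2N$ such that $H_{k+1}(\Delta_{N'})\to H_{k+1}(\Delta_{2N})$ is zero. By Lemmas~\ref{lem:connected} and~\ref{lem:quotient} there is $C'$ such that
\begin{equation}\label{eq:zero}
H_{k+1}(\BB_C/\Delta_{N'})\to H_{k+1}(\BB_{C'}/\Delta_{2N})\quad\text{is zero.}
\end{equation}
We may treat one component of $\TT(\BB_C/\Delta_{N'})$ at a time. Pass to the matrices $Q^+$ and to the components given by Lemma~\ref{lem:components} for $C'$. We obtain a system $\TT^+$ of connected groupoids over both complexes in \eqref{eq:zero}. By \eqref{eq:fibre} and the induction hypothesis, their homology vanishes in degrees $1,\dots,k-1$. So over either complex $B$ the spectral sequence gives a natural exact sequence
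\[H_{k+1}(B)\to H_0(B;H_k(\TT^+))\to H_k(\TT^+(B)).\]
By \eqref{eq:zero}, an element of our kernel becomes zero in the middle term for $\BB_{C'}/\Delta_{2N}$. The map $\phi$ factors through this term, since it is compatible with extension maps.
\end{proof}

\section{From Wagoner's Complex to Flags}\label{sec:matrices}

We keep the assumptions of Section~\ref{sec:flags}. The goal of this section is the following.

\begin{thm}\label{thm:vanishing}
The map $\phi:H_k(\In(Y,Z_0))\to H_k(\In(X,Z_0))$ is zero.
\end{thm}

Fix a class $c$ and a family $K$ carrying it. Constants may now also depend on $K$. The constructions below take place in some $\BB_C$ with $C$ and $c_0$ independent of $\eps$. So we may fix $\eps$, $N$ and $N'$ as in Theorem~\ref{thm:obstruction}. Afterwards we take $n_1$ large, and $o(1)$ refers to $n_1\to\infty$.

Let $Z\subseteq Y$ be the set of points of least period less than $n_1$. Replace $K$ by a finite connected cover on which the monodromy fixes $Z$ pointwise. By transfer it still carries $c$. The shifts $Y_i$, the dimension and the maximal vertex degree $d_K$ do not change.

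Put $n_2=\lfloor n_1/(10d_K+10)\rfloor$. We choose clopen sets $F_i\subseteq Y_i\setminus Z$, one vertex at a time. Start with a marker set with return times at least $n_1$. Move each visit forward by the least amount that puts it at distance at least $n_2$ from the visits to the sets already chosen at adjacent vertices. Inductively all return times are at least $n_1/2$, so an amount less than $n_1/2$ suffices. The set $F_i$ meets every orbit outside $Z$.

Pass to blocks $[-L,L]$ with $L$ large. The \emph{ports} of layer $i$ are the symbols making up $F_i$ and the symbols of the points of $Z$. Let $S$ be the set of all ports. In each layered graph the following hold.
\begin{itemize}
\item Every orbit visits the ports of every layer with bounded gaps.
\item Every path of length less than $n_2-1$ between ports runs along $Z$.
\item There are $O(\lambda^n)$ paths of length $n$ from any vertex, for a fixed $\lambda<r^{-1}$ and uniformly in $L$.
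\end{itemize}

We now describe the whole family by matrices on the one index set $S$. A \emph{position} is a pair (time, layer), ordered lexicographically. A port $v$ of layer $i$ is either \emph{active}, or inactive with a \emph{threshold}, which is a position between $(0,i)$ and the last position at a large time $L'$. These possibilities are ordered linearly, with active first. A \emph{state} $s$ chooses one of them for each port, subject to two conditions:
\begin{itemize}
\item all ports of some layer are active;
\item the layers containing a port which is not at its maximal threshold form a simplex $\tau$ of $K$.
\end{itemize}
Define a matrix $E_s$ on $S$ as follows. Its row $v$ counts the paths in the layered graph of $\tau$ which start in $v$ at time $0$ and end at the first visit to an active port after the threshold of $v$. For an active port use the threshold $(0,i)$.

This needs interpretation if the layer of $v$ is not in $\tau$. Since the monodromy is inert, $v$ has a well defined class in the dimension module of every $Y_j$. For large $L'$ this class is $t^{L'+1}$ times a nonnegative vector of symbols of $Y_j$. Increasing $L'$, we may assume that these vectors are compatible with the matrices $R_{jl}$, and that they are the true path counts when $j$ is equal or adjacent to the layer of $v$. We may also assume that they contain the symbol of the appropriate point of $Z$ when $v$ lies on $Z$. We use these vectors as the numbers of paths from $v$ up to time $L'+1$.

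Write $I-E_s=J_s-D_s$, where $I-J_s$ counts the paths running along $Z$. Thus $D_s\ge0$.

Let $\Omega$ be the cube complex of states inside the product of the ordered sets above. Map $K$ to $\Omega$ as follows: at the point with barycentric coordinates $(x_i)$, put each port of layer $i$ at the fraction $1-x_i/\max_jx_j$ of its range. The core of $E_s$ is canonically the core of the layered graph of $\tau$. So $\Omega$ carries a family of SFTs which pulls back to the given one. From now on let $\Omega$ denote the $k$-skeleton of the component containing the image of $K$, triangulated by increasing chains in its cubes. Then $c$ is represented by a $k$-cycle $\xi$ in $\Omega$.

\begin{lem}\label{lem:states}
Let $s\le s'$ be vertices of a cube of $\Omega$.
\begin{enumerate}[(a)]
\item The graph $E_{s'}$ arises from $E_s$ by skipping a set $A_{ss'}$ which increases with $s'$ and contains no path of more than $k+1$ edges. Its part $A^Z_{ss'}$ along $Z$ satisfies $J_s=(I-A^Z_{ss'})J_{s'}$.
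\item We have $\|J_s^{\pm1}\|\le c_0$, with $c_0$ depending only on $r$ and $\dim K$, and $\nu(A^Z_{ss'})\le k$.
\item The quantities $\|D_s\|$, $\nu(A_{ss'}-A^Z_{ss'})$ and $\nu(D_s-D_{s'})$ are $o(1)$.
\item If $0\le D\le D_s$, then $\det(J_s-D)=(1+o(1))\det J_s$.
\end{enumerate}
\end{lem}
\begin{proof}
Deactivating a port skips the edges into it. Raising the threshold of $v$ skips the edges from $v$ which end at the new threshold. In a path of skipped edges, every edge after the first ends at a port being deactivated. These ports are distinct, since a whole layer stays active. This gives (a).

A row of $I-J_s$ has at most one monomial. A row of $J_s^{-1}$ has at most one monomial for each position in the layers of $\tau$, besides the diagonal. This gives (b).

Edges of $D_s$ have length at least $n_2-1$, so $\|D_s\|=O((\lambda r)^{n_2})$. The matrix $A_{ss'}-A^Z_{ss'}$ lies in at most $k$ rows and columns of $D_s$. Moreover $D_s-D_{s'}=(A_{ss'}-A^Z_{ss'})J_{s'}-A_{ss'}D_{s'}$. This gives (c).

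The quotient in (d) is a product of factors $1-t^n$ over some periodic orbits of $Y$ of lengths $n\ge n_1$.
\end{proof}

Fix a state $s_0$. Put $J=J_{s_0}$ and $U_s=JJ_s^{-1}$, and define $\gamma_s$ by
\[\gamma_sU_s(I-E_s)=I-E_{s_0}.\]
For a cube $\sigma$ let $\Pi_\sigma$ be the partial order generated by the edges skipped between its lowest and highest vertex. It increases with $\sigma$. For $0\le j\le k+1$ put
\[H^j_\sigma=U_s\,T_{\Pi_\sigma[2^{kj}]}\bigl(2^{k(k+1-j)}N'\bigr)\,U_s^{-1}\le\Delta_{N'},\qquad s\in\sigma.\]
Here we enlarge $S$ by the necessary copies of the ports, with no edges. The group does not depend on $s\in\sigma$, because $J_sJ_{s'}^{-1}$ is unipotent and supported on $\Pi_\sigma$. It increases with $\sigma$ and with $j$. For $s\le s'$ in $\sigma$ we have
\[\gamma_s^{-1}\gamma_{s'}=U_s(I-A_{ss'})(I-A^Z_{ss'})^{-1}U_s^{-1}.\]
So for large $n_1$ this element lies in $H^0_\sigma$, at distance $o(1)$ from $I$. In particular $\gamma_s\in\Delta_{N'}$.

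We first contract our cycle without regard to positivity. Let $\CS$ be the following complex. A vertex is a triple $(\gamma,s,D)$, where $\gamma\in\Delta_{N'}$ and $D$ arises from $D_s$ by setting some columns to zero. A tuple of vertices is a simplex if its states lie in a cube $\sigma$, all $\gamma_i^{-1}\gamma_j$ lie in $H^{k+1}_\sigma$, and all $d(\gamma_i,\gamma_j)$ and $\nu(D_i-D_j)$ are at most $C_1\eps$. The group $\Delta_{N'}$ acts on the left. Let $\xi_Y$ and $\xi_Z$ be the images of $\xi$ under $s\mapsto(\gamma_s,s,D_s)$ and $s\mapsto(I,s,0)$.

\begin{lem}\label{lem:signed}
For a suitable constant $C_1$, the cycles $\xi_Y$ and $\xi_Z$ are homologous in $\CS/\Delta_{N'}$.
\end{lem}
\begin{proof}
Set the columns of all $D_s$ to zero one at a time. Each step changes $D_s$ by $o(1)$ in $\nu$. So the first map is homotopic to $s\mapsto(\gamma_s,s,0)$.

For a cube $\sigma$ consider the simplices with $D=0$, with states in $\sigma$, and with $\gamma$'s in one coset of $H^j_\sigma$ at mutual distances at most $c_j'\eps$. Modulo $\Delta_{N'}$ they form a connected complex $\CS^j_\sigma\simeq\Rips_{c_j'\eps}(H^j_\sigma)/H^j_\sigma$. Conjugation by $U_s$ changes $\nu$ by a bounded factor. By Lemma~\ref{lem:triangular}, Theorem~\ref{thm:rips} and Lemma~\ref{lem:quotient}, we can thus choose the constants $c'_j$ such that $\CS^j_\sigma\to\CS^{j+1}_\sigma$ is zero on $H_1,\dots,H_k$. Both $s\mapsto(\gamma_s,s,0)$ and $s\mapsto(I,s,0)$ take $\sigma$ into $\CS^0_\sigma$. The method of acyclic carriers, raising $j$ by one in each degree, gives a chain homotopy between them.
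\end{proof}

To a vertex $(\gamma,s,D)$ attach the matrices $V=\gamma U_s$ and
\[P=V(J_s-D)=\gamma(I-U_sDJ^{-1})J.\]
The middle factor is congruent to $I$ modulo $t^N$, has bounded inverse, and has determinant $1+o(1)$. Divide its first column by the determinant and use the density in Theorem~\ref{thm:rips}. This shows that $P$ is within $O(\eps)$ of $\Gamma_NJ$. The matrices $P$ of a simplex have mutual distances $O(\eps)$, because $J_s^{-1}-J_{s'}^{-1}=J_s^{-1}A^Z_{ss'}$ and $\nu(A^Z_{ss'}D)=o(1)$.

Next we restore positivity on the barycentric subdivision. Only a finite part of $\CS/\Delta_{N'}$ is needed, and we take $S$ finite and large enough for it.

\begin{lem}\label{lem:positive}
One can equivariantly assign to each simplex $\tau$ of $\CS$ of dimension at most $k+1$ matrices $V_\tau,P_\tau$ and a column $y_\tau$ over $R$ such that the following hold.
\begin{enumerate}[(a)]
\item For $\tau_0\subseteq\tau_1\subseteq\tau$ the products of $V_{\tau_0}^{-1}$ with
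\[V_{\tau_1}-V_\tau,\qquad P_{\tau_1}-P_\tau,\qquad V_\tau-P_\tau,\qquad y_\tau-y_{\tau_1}\]
are nonnegative, and the support of $I-V_{\tau_0}^{-1}V_\tau$ has no cycle.
\item $P_\tau$ is within $O(\eps)$ of the matrices $P$ of the vertices of $\tau$. The column $V_\tau^{-1}y_\tau$ is at least $\one$ and has norm $O(1)$.
\item If $\tau$ is a face of a simplex of $\xi_Y$ or $\xi_Z$, then $V_\tau,P_\tau$ are the matrices of its last vertex.
\end{enumerate}
\end{lem}
\begin{proof}
Let $s_\tau$ be the join of the states of $\tau$. We proceed by induction on the dimension. We maintain that $V_\tau=\gamma_\tau U_{s_\tau}$, where $\gamma_\tau$ is $O(\eps)$-close to the $\gamma$'s of $\tau$ and lies in their coset of $H^{k+1}_\sigma$, for every cube $\sigma$ as in the definition of a simplex.

Start with $V=\gamma U_{s_\tau}$ and $P$, where $\gamma$ and $P$ belong to the last vertex $(\gamma,s,D)$. Abbreviate $s_i=s_{\tau_i}$. Up to errors which are $O(\eps)$ in $\nu$, the first three products in (a) are
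\[A^Z_{s_0s_\tau}-A^Z_{s_0s_1},\qquad0,\qquad(I-J_{s_0})-A^Z_{s_0s_\tau}+D.\]
These are nonnegative. The first error is supported on $\Pi=\Pi_\sigma[2^{k(k+1)}]$ and is divisible by $t^{N'}$.

Let $\Lambda$ be the sum, over the proper faces $\tau_0$, of the coefficientwise absolute values of $V_{\tau_0}^{-1}V-I$. It has norm $O(1)$ and is supported on $\Pi$, whose height is bounded. So $(I-\Lambda)^{-1}$ is a nonnegative polynomial matrix of norm $O(1)$. For $B\ge0$ put $M=(I-\Lambda)^{-1}B$. Then
\[V_{\tau_0}^{-1}VM\ge M-\Lambda M=B,\qquad M\ge B.\]

Apply this three times. First let $B$ be the sum of the negative parts of the first products, and replace $V$ by $V-VM$. This preserves the inductive condition. Then recompute $\Lambda$, let $B$ be the sum of the negative parts of the second and third products, and replace $P$ by $P-VM$. In both steps $\nu(M)=O(\eps)$. Finally let $B$ be $\one$ plus the sum of the absolute values of the columns $V_{\tau_0}^{-1}y_{\tau_1}$ for proper faces, and put $y_\tau=VM$.

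In the situation of (c) the first two corrections are zero by Lemma~\ref{lem:states}(a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vanishing}]
With $b$ as in Section~\ref{sec:flags} put
\[Q_\tau=\begin{pmatrix}P_\tau&-y_\tau\\-b&1-a\end{pmatrix},\]
and extend $V_\tau$ by the identity at port $0$. For a chain $\tau_0\subset\dots\subset\tau_p$ define
\[A_l=I-V_{\tau_0}^{-1}V_{\tau_l},\qquad E_l=I-V_{\tau_0}^{-1}Q_{\tau_l}.\]
By Lemma~\ref{lem:positive} both sequences are nonnegative and increasing, $A_p$ has no cycle, and $A_l\le E_l$. The graph $E_0$ is primitive. Modulo $t^{n_0}$ its part on $S$ is $I-J_{s_{\tau_0}}$, which gives the embedding of $Z_0$. Hence $(Q_{\tau_0},\dots,Q_{\tau_p})$ is a simplex of $\BB_C$ for a constant $C$.

Subdivide this simplex by the Alexander--Whitney map into the prisms
\[0=A_0\le\dots\le A_l\le E_l\le\dots\le E_p,\qquad0\le l\le p.\]
Over a prism consider the groupoid of graphs on the ports with nested sets of edges given by these matrices. It is connected and has finite automorphism groups. These groupoids are compatible with faces, where the face omitting $A_0$ is given by skipping $A_1$. So over every subcomplex their total complex has the homology of the complex of prisms. This total complex maps to $\TT(\BB_C/\Delta_{N'})$: the sets $E_j$ give the colors, and skipping the sets $A_j$ gives a string of isomorphisms. By Lemma~\ref{lem:signed}, the lifts of $\xi_Y$ and $\xi_Z$ are thus homologous in $\TT(\BB_C/\Delta_{N'})$.

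It remains to identify these lifts. Along $\xi_Y$ the block $P=I-E_{s_0}$ is constant and only the column $y$ varies. Write $Q(y)$ for the corresponding matrix. Let $G$ be the graph $E_{s_0}$ with an isolated port $0$. Call a column $y$ \emph{realizable} if some graph isomorphic to $G$ can be given a sink with arrival series $P^{-1}y$ from the sources in $S$. By the normal form, sums of realizable columns are realizable.

Increase $C$ by a constant factor. Let $\BB_Y\subseteq\BB_C$ consist of the flags $(Q(y_0),\dots,Q(y_p))$ for which $y_0$ and all $y_l-y_{l-1}$ are realizable. Over such a flag consider the colored graphs of type $(\diag(P,1),Q(y_0),\dots,Q(y_p))$ whose part of color $0$ is isomorphic to $G$. By Lemma~\ref{lem:extension} each of these groupoids maps by a rational equivalence to the component of $Y$ in $\II(Y)$, compatibly with faces. So their total complex has the homology of $\BB_Y\times B\In(Y,Z_0)$. It maps to $\TT(\BB_C)$ by merging the first two colors.

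The lift of $\xi_Y$ factors through this complex, by separating the edges within $S$ from those at port $0$. Its projection to $B\In(Y,Z_0)$ is $c$. Indeed, we may take the edges at active ports to be the actual paths in the layered graphs, and the other edges do not affect the core. The subcomplex of $\BB_Y$ over which the lift lies contracts in $\BB_Y$, through the flags
\[(Q(y),Q(y+\one))\quad\text{and}\quad(Q(\one),Q(y+\one)).\]
So the lift is homologous to the extension of $c$ to $\TT(Q(\one))$. On that class $\phi$ takes the value $\phi(c)$.

The same argument applies to $\xi_Z$, with $P=J$ and with the finite system $Z$ in place of $Y$. As $\In(Z,Z_0)$ is finite, the lift of $\xi_Z$ is homologous to zero. Theorem~\ref{thm:obstruction} now gives $\phi(c)=0$.
\end{proof}

\section{The Homology of the Automorphism Group}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
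We may assume that $X$ is infinite. We use induction on $k$, simultaneously for all pairs $(X,Z_0)$; for $k=1$ the hypothesis is empty. By Theorem~\ref{thm:lower} it suffices to show that $H_k(\In(Y,Z_0))\to H_k(\In(X,Z_0))$ is zero for each nonempty SFT $Z_0\subseteq Y\subsetneq X$. Such a $Y$ has smaller entropy than $X$. Let $Z_0'\supseteq Z_0$ be the set of its points of least period less than a large $n_0$. The group $\In(Y,Z_0')$ has finite index in $\In(Y,Z_0)$, so it surjects on homology. By Theorem~\ref{thm:vanishing}, its classes of degree $k$ already die in $\In(X,Z_0')$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Let $X$ have period $p$. Inert automorphisms preserve the $p$ cyclic classes, and restriction identifies $\In(X)$ with the inert group of the $p$-th power of the shift on one class. That system is mixing. So $\In(X)$ is rationally acyclic, and the Hochschild--Serre spectral sequence gives the isomorphism.

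For the full $n$-shift the image of $\rho$ is the group of positive units of $\Z[1/n]$, see \cite{BLR}. This gives (a). In general the image lies in some $\mathrm{GL}_d(\Z[1/m])$, which has finite virtual cohomological dimension. This gives (b). Finally (c) holds because the abelianization of $\In(X)$ is a torsion group.
\end{proof}

\appendix
\section{Rips Complexes of Matrix Groups}\label{sec:rips}

We prove Theorem~\ref{thm:rips}. Let $G_N$ be the group in question, taken over the integer power series of finite norm. We first prove the connectivity statement for $G_N$. All constants depend only on $q$ and $r$.

\emph{Local contractions.} Near $I$ the distance $d$ is comparable to the $\nu$-distance of matrices. Consider a finite set of matrices $I+F$ near $I$. Truncate all entries at a high degree. Then take one coefficient after another and cut it off at absolute value $n$, for $n$ decreasing to $0$. Each operation is $1$-Lipschitz for $\nu$, does not increase $\nu(F)$, and moves points by at most $r^N$. For the special linear group, follow it by dividing the first column by the determinant. This retraction is uniformly Lipschitz near $I$, since $|\operatorname{tr}F|\le\nu(F)$.

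Thus, for $\delta\ge r^N$, a finite subcomplex of $\Rips_\delta$ lying in a small ball contracts in $\Rips_{O(\delta)}$, inside a ball of comparable radius. Applying this skeleton by skeleton, we find constants $\eta>0$ and $C_0$ with the following property.
\begin{itemize}
\item[(L)] Let $r^N\le\delta\le\delta'\le\eta$. Every map from a finite complex of dimension at most $q+1$ to $\Rips_{\delta'}(G_N)$ is homotopic in $\Rips_{C_0\delta'}$ to a map into $\Rips_{C_0\delta}$. The homotopy is relative to any subcomplex already mapped to $\Rips_\delta$.
\end{itemize}
Consider the statement
\[(*_N)\qquad\Rips_{C_0r^N}(G_N)\subseteq\Rips_\eta(G_N)\text{ is $q$-trivial.}\]
It implies that $\Rips_\eps(G_N)\subseteq\Rips_{C_0\eps}(G_N)$ is $q$-trivial for $r^N\le\eps\le\eta/C_0$. Indeed, use (L) to move a sphere to scale $C_0r^N$, fill it at scale $\eta$, and use (L) again on the resulting disk, relative to its boundary. We prove $(*_N)$ by downward induction on $N$. Because (L) resets the constant to $C_0$ at each step, losses do not accumulate.

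\emph{Large $N$.} Let $m$ be the size of the matrices, and suppose that $mr^N$ is very small. Let $G_{\mathbb R}$ be the same group with real coefficients. The substitutions $t\mapsto ut$, $0\le u\le1$, are homomorphisms which do not increase $d$ and depend continuously on $u$. So $G_{\mathbb R}$ is connected, and finite subcomplexes of $\Rips_\delta(G_{\mathbb R})$ contract in $\Rips_{2\delta}(G_{\mathbb R})$.

Near $I$, rounding coefficients and correcting the determinant moves a point into $G_N$ by a distance $O(mr^N)$. By left invariance, every point within a small fixed distance of $G_N$ is within $O(mr^N)$ of it. By connectedness, all of $G_{\mathbb R}$ is. Moving the vertices of a contraction into $G_N$ proves $(*_N)$.

\emph{From $N+1$ to $N$.} The coefficient of $t^N$ defines a homomorphism $\pi$ from $G_N$ onto a lattice of integer matrices, with kernel $G_{N+1}$. The lattice consists of the matrices supported on $\Pi$, or of those with trace zero. Give it the norm $\nu(t^NF)$. Then $\pi$ does not increase distances, and small elements have lifts of comparable size.

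Take a sphere in $\Rips_{C_0r^N}(G_N)$. Its image bounds a disk in the Rips complex of the lattice at scale $O(r^N)$, by cutting off coefficients as above and correcting the trace in one entry. We lift this disk skeleton by skeleton, keeping the lift of each simplex in the preimage of a ball of radius $O(r^N)$ around it. Such a preimage lies within $O(r^N)$ of a coset of $G_{N+1}$. So the boundary sphere of each simplex can be moved into that coset and filled there at scale $O(r^N)$, by the induction hypothesis. There are at most $q+2$ stages. Hence the sphere bounds at scale $O(r^N)$. This proves $(*_N)$ whenever $r^N\le1/C$ for a suitable constant $C$.

\emph{Density.} By the case of $0$-spheres, $G_N$ is generated by elements close to $I$. Gaussian elimination writes such an element as a product of elementary matrices of level $t^N$ and blocks
\[\diag(u,u^{-1})=e_{12}(u)\,e_{21}(-u^{-1})\,e_{12}(u-1)\,e_{21}(1)\,e_{12}(-1)\]
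with $u\equiv1$ modulo $t^N$. Truncating the entries of all elementary factors at a high degree gives arbitrarily good approximations by polynomial matrices of level $t^N$ and determinant one. For triangular groups density is clear. Finally, moving the vertices of a filling slightly into the dense subgroup proves Theorem~\ref{thm:rips}. \qed

\end{document}
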